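\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand\cD{{\mathcal D}}
\newcommand\cF{{\mathcal F}}
\newcommand\cK{{\mathcal K}}
\newcommand\cN{{\mathcal N}}
\newcommand\cT{{\mathcal T}}
\newcommand\fA{{\mathfrak A}}
\newcommand\RR{\mathbb R}
\newcommand\EE{\mathbb E}
\newcommand\ess{{\rm ess}}
\newcommand\id{{\rm id}}
\newcommand\Ker{\mathop{\rm Ker}\nolimits}
\newcommand\dist{\mathop{\rm dist}\nolimits}
\newcommand\tr{\mathop{\rm tr}\nolimits}

\begin{document}
\title[The symbol sequence and the spectral gap]{The transverse symbol
sequence and the spectral gap for almost every foliated bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

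\begin{abstract}
We prove that, for almost every foliated bundle with free holonomy group, the
kernel of the transverse principal symbol map consists exactly of the compact
operators. No amenability is assumed. We deduce that almost every pair of
volume preserving diffeomorphisms of a closed connected manifold of dimension
at least two is ergodic, has a spectral gap, and has the optimal (Ramanujan)
essential spectrum.
\end{abstract}
\maketitle

\section*{Introduction}
The essential norm of a pseudodifferential operator of order zero on a closed
manifold $X$ is the supremum of its principal symbol. The cosphere bundle can
therefore be recovered from operators:
\[
\bar\Psi^0(X)/\cK\cong C(S^*X).
\]
Through this isomorphism Egorov's theorem identifies the quantum evolution
with the geodesic flow. Connes \cite{Co} used the left-hand side to define
cosphere bundles of noncommutative spaces.

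For the leaf space of a foliation, Kordyukov \cite{Ko} obtained a surjection
from the corresponding quotient onto an algebra of transverse symbols, and
showed for Riemannian foliations that it intertwines the quantum and classical
flows. Its kernel was left undetermined. Without amenability, injectivity is a
strong spectral statement. For example, let the holonomy be freely generated
by $k$ diffeomorphisms of $X$, and let $U_1,\dots,U_k$ be the associated
unitary operators in $L^2(X)$. Then injectivity implies
\[
\Bigl\|\sum_{i=1}^k(U_i+U_i^{-1})\Bigr\|_\ess=2\sqrt{2k-1},
\]
which is the bound that defines Ramanujan graphs.

We prove that injectivity holds for almost every $k$-tuple of diffeomorphisms
of any closed manifold. More precisely, it holds with probability one after an
arbitrarily $C^\infty$-small random perturbation of an arbitrary tuple. The
same is true within the volume preserving and the symplectic groups, where we
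also obtain ergodicity and a spectral gap. This settles, for these groups, the
analogue of the spectral gap problem for random rotations. The problem for
rotations themselves is not settled here. Earlier work is discussed in
Remarks~\ref{r:amen}, \ref{r:method} and~\ref{r:gap}.

\bigskip
\centerline{\textbf{Contents}}
\medskip

\noindent 1. Preliminaries and main results

1.1 Pseudodifferential operators with shifts

1.2 Random diffeomorphisms

1.3 The symbol sequence

1.4 The spectral gap

1.5 Foliated bundles

\noindent 2. Proof of the main theorem

2.1 Approximate stabilizers

2.2 A Haagerup inequality at high frequencies

2.3 The essential norm

\noindent 3. Spectral gap and geometry of foliated bundles

\section{Preliminaries and main results}
\subsection{Pseudodifferential operators with shifts}
Let $X$ be a closed connected Riemannian manifold of dimension $q\ge1$, with
distance $d$. Put $\Lambda=(1+\Delta)^{1/2}$ and
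$\|u\|_{H^\nu}=\|\Lambda^\nu u\|$. A diffeomorphism $\psi$ acts on
half-densities by a unitary operator $U_\psi$ in $L^2(X)$. We write $\cK$ for
the compact operators, $\|\cdot\|_\ess$ for the norm modulo $\cK$,
$\Psi^0(X)$ for the classical pseudodifferential operators of order zero,
$\bar\Psi^0(X)$ for their norm closure, and $\sigma$ for the principal symbol.

Conjugation by $U_\psi$ preserves $\Psi^0(X)$ and transports $\sigma$ by the
lift of $\psi$ to $S^*X$. There is $r_0=r_0(q)$ such that, for each
$a\in\Psi^0(X)$,
\begin{equation}\label{e:pdo}
\|[a,\theta]\|_{H^{-1}\to L^2}\le C_a\|\theta\|_{C^{r_0}},\qquad
\|U_\psi aU_\psi^{-1}-a\|\le C_a\dist_{C^{r_0}}(\psi,\id)
\end{equation}
for smooth functions $\theta$ and for $\psi$ near the identity in $C^{r_0}$.
Both estimates express the fact that a commutator loses one order. For the
second, write $\psi$ as the time one map of a small time dependent vector
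field.

Let $\Gamma$ be the free group on a set $\Sigma$ of $k\ge2$ generators. Denote
by $|g|$ the word length, by $\Gamma_m$ the ball $\{|g|\le m\}$, and by
$\lambda$ the left regular representation. A tuple of diffeomorphisms
$f=(f_s)_{s\in\Sigma}$ defines an action $g\mapsto f_g$ on $X$ and on $S^*X$.
Put $U_g=U_{f_g}$, and let $\fA_f$ be the norm closure of the finite sums
\begin{equation}\label{e:A}
A=\sum_g a_gU_g,\qquad a_g\in\Psi^0(X).
\end{equation}
The symbol of such a sum is the element $\sum\sigma(a_g)u_g$ of the reduced
crossed product $C(S^*X)\rtimes_r\Gamma$. The norm
$\|\sum\alpha_gu_g\|_r$ in this algebra is the supremum over $\xi\in S^*X$ of
the norms of the matrices $(\alpha_{vw^{-1}}(v\xi))_{v,w\in\Gamma}$ in
$\ell^2(\Gamma)$.

We will use three facts about crossed products. The first two can be found in
\cite[Chapters 4 and 5]{BO}, and the third is proved in \cite{AS}.
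\begin{enumerate}
\item[(F1)] (Fell absorption.) The norm of $\sum a_gu_g$ in
$\bar\Psi^0(X)\rtimes_r\Gamma$ is the norm of the operator
$A_\lambda=\sum a_gU_g\otimes\lambda_g$.
\item[(F2)] (Exactness of $\Gamma$.) The functor $\rtimes_r\Gamma$ preserves
short exact sequences.
\item[(F3)] Let $\Gamma$ act on a compact space $Z$ so that the fixed set of
each $g\ne1$ has empty interior. Then a $*$-homomorphism of
$C(Z)\rtimes_r\Gamma$ which is injective on $C(Z)$ is injective.
\end{enumerate}

\subsection{Random diffeomorphisms}\label{s:random}
Let $\cD$ be one of the following groups of $C^\infty$ diffeomorphisms of $X$:
all diffeomorphisms; those preserving the Riemannian density, if $q\ge2$; or
those preserving a symplectic form whose density is the Riemannian one. We
call the last two cases \emph{conservative}. Our random elements of $\cD$ are
infinite products of independent small displacements at all positions and
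scales.

For each $s\in\Sigma$, fix finitely many charts $\varkappa$ with image
$B(0,3)\subset\RR^q$ such that the sets $\varkappa^{-1}B(0,1)$ cover $X$. In
the conservative cases they should take the density or the symplectic form to
a constant multiple of the standard one. Fix vector fields $V_t$ on $\RR^q$,
depending linearly on $t\in\RR^q$, supported in $B(0,4)$ and equal to $t$ on
$B(0,3)$. In the conservative cases we take them divergence free or
Hamiltonian, by cutting off a potential of the constant field. Finally, fix a
smooth probability density $\vartheta$ supported in $B(0,1)$ and an integer
$j_*\ge3$.

A \emph{cell} of level $j\ge j_*$ and label $s$ is a triple
$c=(s,\varkappa,y)$, where $y$ belongs to a fixed maximal $2^{-j}$-separated
subset of $B(0,1)$. Put
\[
Q_c(\rho)=\varkappa^{-1}B(y,\rho2^{-j}),\qquad \varepsilon_j=j^{-j}.
\]
For a given level and label there are $O(2^{qj})$ cells, the sets $Q_c(1)$
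cover $X$, and the sets $Q_c(6)$ have bounded overlap. Fix $D$ such that the
diameter of $Q_c(6)$ is at most $D2^{-j}$. For $|t|\le1$, let $\psi_{c,t}\in\cD$
be the time one map of the field $\varepsilon_jV_t(2^j(\,\cdot-y))$ in the
chart $\varkappa$. It is supported in $Q_c(4)$, and on $Q_c(2)$ it is the
translation by $\varepsilon_jt$.

Let $\omega=(t_c)$ be independent random vectors with density $\vartheta$.
List the cells with label $s$ as $c_1,c_2,\dots$ in order of nondecreasing
level, and put
\[
\phi_s=\lim_{i\to\infty}\psi_{c_1,t_{c_1}}\circ\dots\circ\psi_{c_i,t_{c_i}}.
\]
The $C^r$ distances to the identity of the factors of level $j$ have sum
$O_r(2^{(q+r)j}\varepsilon_j)$, which decreases faster than any exponential.
Hence the product converges in $\cD$, uniformly in $\omega$. If $j_*$ is large,
it lies in any prescribed $C^\infty$ neighborhood of the identity.

\begin{defn}
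A property holds for \textbf{almost every} $f\in\cD^\Sigma$ if, for all
choices made above and all $h,h'\in\cD^\Sigma$, it holds with probability one
for $f_s=h_s\phi_sh_s'$.
\end{defn}

Such a property is prevalent in the sense of \cite{Ch,HSY}, with two-sided
translations. In particular, it holds on a $C^\infty$ dense set. Conjugating
$\phi_s$ by $h_s'$ only changes the charts, so in the proofs we take
$f_s=h_s\phi_s$.

The letter $C$ denotes constants independent of $\omega$, which may change from
line to line. The summability above and the chain rule give the following
properties, for every fixed $r$.
\begin{enumerate}
\item[(D1)] The $C^r$ norm of $f_g$, and the norms of $U_g$ in $H^{\pm1}$, are
at most $C^{|g|+1}$.
\item[(D2)] If $c$ has label $s$ and large level $j$, then
$f_s=f'\circ\psi_{c,t_c}\circ f''$. Here $f'$ and $f''$ do not depend on $t_c$,
they and their inverses are bounded in $C^r$, and $f''$ moves points by at most
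$4^{-j}$. In particular, outside $Q_c(5)$ the map $f_s$ does not depend on
$t_c$.
\item[(D3)] If $j$ is large, $\omega$ and $\omega'$ differ only at level $j$,
and $|g|\le\sqrt j$, then
$\dist_{C^r}((f_g^{\omega'})^{-1}f_g^\omega,\id)\le8^{-j}$.
\end{enumerate}

\subsection{The symbol sequence}
We can now state our main theorem.

\begin{thm}\label{t:main}
For almost every $f\in\cD^\Sigma$, each $f_g$ with $g\ne1$ has at most
countably many fixed points, and
\[
\Bigl\|\sum_ga_gU_g\Bigr\|_\ess=\Bigl\|\sum_g\sigma(a_g)u_g\Bigr\|_r
\]
for all finite sums \eqref{e:A}. Thus the symbol map gives an exact sequence
\[
0\longrightarrow\cK\longrightarrow\fA_f\longrightarrow
C(S^*X)\rtimes_r\Gamma\longrightarrow0,
\]
and an element of $\fA_f$ is Fredholm if and only if its symbol is invertible.
\end{thm}

\begin{rem}\label{r:amen}
For amenable groups, isomorphism theorems of this kind are due to Antonevich
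and Lebedev \cite{AL}. They extend to topologically free actions which are
amenable on $S^*X$, since the full and reduced crossed products then agree.
This does not explain Theorem~\ref{t:main}. If the $f_s$ are $C^1$ close to
isometries, the action on $S^*X$ is never amenable. Indeed, amenability would
make the representation of $\Gamma$ in $L^2(T^*X)$ weakly contained in
$\lambda$, whereas the indicator of the unit ball bundle is almost invariant.

Some exceptional set is necessary. A free group of rotations of $S^2$, acting
on $S^2\times S^1$, fixes an infinite dimensional subspace of $L^2$.
\end{rem}

\begin{rem}\label{r:method}
For constant $a_g$, the theorem says that the $U_s$ generate $C_r^*(\Gamma)$ in
the Calkin algebra. This is a counterpart of Friedman's theorem \cite{Fr} and
of strong convergence for random matrices and permutations \cite{HT,BC}. In
those results, the number of random variables is at least comparable to the
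dimension. Here smoothness leaves only $\ell^{o(1)}$ variables which are
visible at frequency $\ell$.

Our strategy is modeled on a theorem of Mohanty, O'Donnell and Paredes
\cite{MOP}; see also \cite{BL,OW}. They show that random signs on the edges of
a large regular graph give an almost optimal norm, provided that no ball of a
certain doubly logarithmic size contains two cycles. In place of their count of
closed walks, we prove a random version of the inequality of Haagerup \cite{Ha}
in the operator valued form of Buchholz \cite{Bu}. The control of short cycles
uses Stallings foldings \cite{St} and perturbation along an orbit, in the
spirit of Kaloshin and Hunt \cite{KH}.
\end{rem}

\subsection{The spectral gap}
Put
\[
R=\frac1{2k}\sum_{s\in\Sigma}(U_s+U_s^{-1}),\qquad
\varrho=\frac{\sqrt{2k-1}}k<1.
\]

\begin{thm}\label{t:gap}
For almost every $f\in\cD^\Sigma$:
\medskip\par
(1) The essential spectrum of $R$ is $[-\varrho,\varrho]$.
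\medskip\par
(2) In the conservative cases, the norm of $R$ on the functions of mean zero is
less than $1$. In particular, the action is ergodic and has a spectral gap.
\end{thm}

Near isometries one can follow every single orbit. Let $\cT u$ be the average
of the $2k$ functions $u\circ f_s^{\pm1}$. A probability measure is stationary
if it is fixed by $\cT^*$.

\begin{thm}\label{t:orbit}
The following holds for almost every $f\in\cD^\Sigma$. Suppose that all
$f_s^{\pm1}$ are $L$-Lipschitz and that $\varrho L^{r+2q}<1$ for an integer
$r\ge0$. Then every stationary measure has a $C^r$ density. In the conservative
cases there are $C_f>0$ and $\gamma_f<1$ such that
\[
\sup_{x\in X}|\cT^nu(x)|\le C_f\gamma_f^n\|u\|_{C^q}
\]
for all $n\ge0$ and all $u\in C^q(X)$ of mean zero.
\end{thm}

\begin{rem}\label{r:gap}
Lubotzky, Phillips and Sarnak \cite{LPS} obtained the bound $\varrho$ for
certain arithmetic rotations of $S^2$. A gap is known for dense subgroups of
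compact simple Lie groups with algebraic generators \cite{BG,BS}. Whether
almost every tuple of rotations has a gap is an open problem; see
\cite{GJS,PS}. For diffeomorphisms, DeWitt and Dolgopyat \cite{DD} prove an
essential gap under a hypothesis of expansion on average. Tuples with such
expansion and many generators exist on every closed manifold \cite{ES}.
Theorem~\ref{t:gap} needs no expansion, applies to two generators, and gives the
exact essential spectrum. As far as we know, even the density of pairs with a
spectral gap is new.
\end{rem}

\begin{ex}
Let $X=\RR/\mathbb Z$ and $k=2$. Take $f_1,f_2$ satisfying
Theorem~\ref{t:gap}(1), with $0<f_i'<4/3$, and let $f_3$ be an irrational
rotation. Then there is $c>0$ such that
$\max_i|f_iE\,\triangle\,E|\ge c|E|$ whenever $|E|\le1/2$. Otherwise, let $u_n$
be the normalizations of $1_{E_n}-|E_n|$ for a sequence of counterexamples.
They tend weakly to zero because $f_3$ is ergodic, while
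$\liminf\langle Ru_n,u_n\rangle>\sqrt3/2=\varrho$, a contradiction. This is a
probabilistic construction of continuous monotone expanders, which Bourgain and
Yehudayoff \cite{BY} first obtained from sum-product theory.
\end{ex}

\subsection{Foliated bundles}
Let $\tilde B\to B$ be a connected Galois covering of a closed Riemannian
manifold, with group $\Gamma$. The suspension of $f$ is the manifold
$M=(\tilde B\times X)/\Gamma$, foliated by the images of the sets
$\tilde B\times\{x\}$. Denote this foliation by $\cF$ and its leafwise
Laplacian, acting on half-densities, by $\Delta_F$.

We use the transverse calculus of \cite[Sections 1.1 and 1.4]{Ko}. In foliated
charts, an operator of class $\Psi^{0,-\infty}(M,\cF)$ has a smooth kernel
along the leaves and is pseudodifferential of order zero across them. Its
symbol is a kernel on the groupoid $G_{\cF_N}$, the lift of the holonomy
groupoid to the conormal bundle. Let $\bar\Psi^{0,-\infty}(M,\cF)$ be the
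closure of the operators in $L^2(M)$, and let $\bar S^0(G_{\cF_N})$ be the
closure of the symbols in the regular representations of $G_{\cF_N}$.

\begin{thm}\label{t:fol}
For almost every $f\in\cD^\Sigma$, the sequence
\[
0\longrightarrow\cK(L^2(M))\longrightarrow\bar\Psi^{0,-\infty}(M,\cF)
\stackrel{\bar\sigma}{\longrightarrow}\bar S^0(G_{\cF_N})\longrightarrow0
\]
is exact. Moreover, the essential spectrum of $\Delta_F$ in $L^2(M)$ equals the
spectrum of the Laplacian in $L^2(\tilde B)$.
\end{thm}

\begin{rem}
The final remark of \cite{Ko} infers amenability of the holonomy groupoid from
the equality $\Ker\bar\sigma=\cK$. For general foliations this implication
fails. In the conservative cases $\Gamma$ preserves a probability measure on
$X$, so the groupoid in Theorem~\ref{t:fol} is not amenable. The reason is that
the foliation algebra, represented in $L^2(M)$, may itself contain compact
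operators.

Our perturbations do not preserve the class of Riemannian foliations. For the
suspension of a free group of rotations of $S^2$, the equality
$\Ker\bar\sigma=\cK$ would imply a spectral gap, and we do not decide it.
\end{rem}

\section{Proof of the main theorem}
We first show that no point is almost fixed by two noncommuting short words,
with a quantitative bound. We then use the parameters of a single level to
estimate operators at high frequencies.

\subsection{Approximate stabilizers}
By a \emph{graph} we mean a finite connected directed graph with edges labeled
by $\Sigma$. Its rank is the rank of its fundamental group. A graph is
\emph{folded} if no two edges with the same label have the same origin or the
same end. Any graph can be folded by successively identifying such edges. A
label preserving map from a folded graph is locally injective, and hence
injective on fundamental groups \cite{St}. A \emph{core} is a folded graph all
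of whose vertices have degree at least two.

An \emph{$\eta$-realization} of a graph is a map $p$ from its vertices to $X$
such that $d(f_s(p(u)),p(v))\le\eta$ for every edge from $u$ to $v$ with label
$s$. It is \emph{$j$-separated} if $d(p(u),p(v))>D2^{-j}$ for all $u\ne v$.

If two vertices whose positions are within $C\eta$ are identified, the quotient
has a $C'\eta$-realization. Each fold is an identification of this kind.
Therefore, for a graph with at most $r$ edges, identifying two $\eta$-close
vertices and folding turns an $\eta$-realization into a $C^r\eta$-realization.

\begin{lem}\label{l:prob}
Let $\Theta$ be a core of rank $\rho\in\{1,2\}$ with at most $r$ edges and a
base vertex. Let $j$ be large, let $0<\eta<1$, and let $Z\subset X$ be a
maximal $\eta$-separated set. Denote by $\nu$ the number of $z\in Z$ for which
some $j$-separated $\eta$-realization sends the base vertex within $\eta$ of
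$z$. Then
\[
\EE\,\nu\le\eta^{q(\rho-1)}\bigl(C^r2^j/\varepsilon_j\bigr)^{q\rho}.
\]
\end{lem}

\begin{proof}
Fix a spanning tree, and let $e_1,\dots,e_\rho$ be the remaining edges. Given a
realization, choose a cell $c_i$ of level $j$, with the label of $e_i$, such
that the origin of $e_i$ is sent into $Q_{c_i}(1)$. Any other edge with this
label has a different origin, which is sent outside $Q_{c_i}(5)$ by separation.
So the cells $c_i$ are distinct, and by (D2) the parameter $t_{c_i}$ enters
only the condition for $e_i$.

Fix $z$, the cells $c_i$, and all parameters other than the $t_{c_i}$. Suppose
that two values $(t_i)$ and $(t_i')$ of $(t_{c_i})$ admit realizations $p$ and
$p'$ with these data. Following the tree from the base vertex, we get
$d(p(v),p'(v))\le C^r\eta$ for all $v$. By (D2), $\psi_{c_i,t}$ acts as a
translation in the condition for $e_i$. Comparing this condition for $p$ and
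$p'$ gives $\varepsilon_j|t_i-t_i'|\le C^r\eta$. Hence the admissible values
have probability at most $(C^r\eta/\varepsilon_j)^{q\rho}$. There are
$O(\eta^{-q})$ choices of $z$ and $O(2^{jq\rho})$ choices of cells.
\end{proof}

We define a \emph{reduction} of a core of rank two as follows. Identify two
distinct vertices and fold. The result is a core, and its rank is at least two
because its fundamental group is not abelian. If the rank is larger than two,
pass to a subgraph which is a core of rank two and has the least possible
number of edges.

\begin{lem}\label{l:chain}
A sequence of successive reductions of a core of rank two with at most $r$
edges has length $O(\log^2r)$.
\end{lem}

\begin{proof}
A core of rank at least three contains a core of rank three, and the latter
consists of at most six arcs between branch vertices. Delete the longest arc.
One of the remaining components has rank two. Thus a reduction in which the rank
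exceeds two multiplies the number of edges by at most $5/6$.

Now consider reductions $\Theta_0\to\dots\to\Theta_l$ in which the rank never
exceeds two, so that the maps are surjective. Suppose that $\Theta_l$ has more
than half as many edges as $\Theta_0$. Then some edge of $\Theta_l$ has exactly
one preimage in $\Theta_0$, and hence in each $\Theta_i$. Delete these edges.
What remains of $\Theta_i$ has one or two components, each containing exactly
one cycle. The induced maps are surjective and locally injective, but not
injective on vertices.

Under each map a cycle covers a cycle. If the degree is one, the map of the
corresponding component is locally injective and surjective on fundamental
groups, so it is injective by uniqueness of path lifting. Consequently, at each
step either two components are sent to the same one, which can happen only
once, or the length of a cycle is at least halved. Hence $l\le2\log_2r+1$.

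It follows that any run of more than $2\log_2r+1$ reductions multiplies the
number of edges by at most $5/6$.
\end{proof}

\begin{prop}\label{p:stab}
With probability one:
\medskip\par
(1) Only countably many points of $X$ have a nontrivial stabilizer.
\medskip\par
(2) For all large $m$ and all $x\in X$, the set
\[
\{g\in\Gamma_m:\ d(f_g(x),x)\le\exp(-e^{m^{1/4}})\}
\]
is contained in a cyclic subgroup.
\end{prop}

\begin{proof}
(1) If $x$ has a nontrivial stabilizer, the Schreier graph of its orbit
contains an embedded cycle. This gives a $0$-realization of a core of rank one,
which is $j$-separated for all large $j$. Fix the core and $j$, and let
$\eta\to0$ along a sequence in Lemma~\ref{l:prob}. By Fatou's lemma, there are
almost surely only finitely many such realizations. This proves (1).

(2) Put $r=2m$ and $I=\lceil\log^3r\rceil$. Define
\[
j_0=r^2,\qquad j_{i+1}=\lceil10j_i\log j_i\rceil,\qquad\eta_i=2^{-j_i/2}.
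\]
Then $\eta_{i+1}\le\varepsilon_{j_i}^3$. Since
$\log j_{i+1}\le\log j_i+\log\log j_i+3$, induction gives
$\log j_I=O(\log^4r)$.

By Lemma~\ref{l:prob}, a given core of rank two with at most $r$ edges has a
$j_i$-separated $\eta_{i+1}$-realization with probability at most
$(C^r4^{j_i}\varepsilon_{j_i})^q\le2^{-r^2}$. There are at most $C^r$ such
cores. By the Borel--Cantelli lemma, almost surely none of these events, with
$i<I$, occurs when $r$ is large.

For such $r$, every $\eta_{i+1}$-realization of such a core has two distinct
vertices at distance at most $D2^{-j_i}$. Since $C^r2^{-j_i}\le\eta_i$, the core
has a reduction with an $\eta_i$-realization. A core with an
$\eta_I$-realization would therefore admit $I$ successive reductions, contrary
to Lemma~\ref{l:chain}.

Suppose that the set in (2) contains noncommuting elements $g$ and $h$. Fold
the bouquet of two loops which spell them, and prune its hanging trees. Since
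$g$ and $h$ generate a free group of rank two, we obtain a core of rank two
with at most $r$ edges. It has a realization with error
$C^r\exp(-e^{m^{1/4}})\le\eta_I$, which is impossible. Finally, pairwise
commuting elements of $\Gamma$ lie in a cyclic subgroup.
\end{proof}

\subsection{A Haagerup inequality at high frequencies}\label{s:haag}
Let $N$ be a large integer, and let $\Pi=\Pi_N$ be the spectral projection of
$\Lambda$ for the interval $[2^N,2^{2N})$. Put
\[
j=\lfloor\sqrt N\rfloor,\qquad\delta=2^{-j},\qquad
m=\lfloor\log^2N\rfloor,\qquad n=N^3.
\]
Then $C^{m^2}=\delta^{-o(1)}$, and both $\delta^{-1}$ and $\varepsilon_j^{-1}$
are $2^{o(N)}$.

In this subsection all cells have level $j$, and the parameters of the other
levels are fixed. Let $\Omega$ be the probability space of the remaining
parameters $t=(t_c)$. The operators $U_g$ depend on $t$. We reserve the notation
$g\cdot x$ for the action at $t=0$, and assume:
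\begin{enumerate}
\item[(G)] For every $x$, the set
$\{g\in\Gamma_{2m}:d(g\cdot x,x)\le\delta^{1/2}\}$ is contained in a cyclic
subgroup.
\end{enumerate}
Elements of $\Gamma$ are written as reduced words. A suffix of a word is the
part of it which acts first.

\begin{lem}\label{l:count}
Let $x,y\in X$.
\medskip\par
(1) At most $Cm$ words $w\in\Gamma_m$ satisfy $d(w\cdot x,y)\le\delta^{3/4}$.
\medskip\par
(2) At most $Cm^2$ words $w\in\Gamma_m$ have a proper, possibly empty, suffix
$w'$ with $d(w\cdot x,w'\cdot x)\le\delta^{3/4}$.
\end{lem}

\begin{proof}
The set in (G) has at most $4m+1$ elements. If $w$ and $w'$ both satisfy the
condition in (1), then $w^{-1}w'$ belongs to this set by (D1). This proves (1).

In (2), the element $h=w^{-1}w'$ belongs to the same set. Put $v=w'^{-1}$, so
that $w^{-1}=vv'$ is a reduced product with $v'\ne1$. Then $h=vv'v^{-1}$. Every
positive power of $v'$ begins with the first letter of $v'$, so $v$ is a prefix
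of the infinite reduced word $\lim_{i\to+\infty}h^i$. Hence $h$ and $|w'|$
determine $w'$, and then $w$.
\end{proof}

\begin{prop}\label{p:haag}
Assume {\rm(G)}. Let $b_g$ be operators which do not depend on $t$, vanish for
$|g|>m$, and satisfy
\begin{equation}\label{e:b}
\|b_g\|\le\delta^{-1},\qquad
\|[b_g,\theta]\|_{H^{-1}\to L^2}\le\delta^{-1}\|\theta\|_{C^{r_0}}
\quad(\theta\in C^\infty(X)).
\end{equation}
Put
\[
T_g=b_gU_g,\qquad T=\sum_gT_g,\qquad
\beta=\sup_t\bigl\|(T_{vu})_{v,u\in\Gamma_m}\bigr\|.
\]
If $N$ is larger than a constant independent of the fixed parameters and of the
$b_g$, then
\[
\|\Pi T\Pi\|\le N^4\beta+2^{-N/2}
\]
with probability at least $1-2^{-N}$.
\end{prop}

\begin{proof}
\emph{Step 1. Locality.}
Choose a nonnegative smooth partition of unity $(\chi_z)$ with
$O(\delta^{-2q})$ elements, where $\chi_z$ is supported in the ball
$B(z,\delta^2)$ and $\|\chi_z\|_{C^1}\le C\delta^{-2}$.

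Let $g=\ell_r\cdots\ell_1$ be a reduced word with $r\le m$, and put
$z_i=\ell_i\cdots\ell_1\cdot z$, $z_0=z$. Define the \emph{site} of the $i$th
step of $(z,g)$ by
\[
y_i=(s,z_{i-1})\quad\text{if }\ell_i=s,\qquad
y_i=(s,z_i)\quad\text{if }\ell_i=s^{-1}.
\]
Sites lie in $\Sigma\times X$, where different copies of $X$ are at infinite
distance. When comparing a site with $Q_c(\rho)$, we place this set in the copy
given by the label of $c$. For each site $y$, choose a cell $c(y)$ with
$y\in Q_{c(y)}(1)$.

By (D1) and (D3), for every $t$, the trajectory along $g$ of any point in the
support of $\chi_z$ stays within $C^m\delta^2=o(\delta)$ of $(z_i)$. By (D2),
$U_g\chi_z$ depends on $t_c$ only through those steps for which
$y_i\in Q_c(6)$. In particular, it depends on at most $Cm$ parameters.

\emph{Step 2. Reduction to low degree.}
Regard $T$ as a single operator in $L^2(\Omega)\otimes L^2(X)$. Let $\EE_c$ be
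the orthogonal projection given by integration in $t_c$. For a set $S$ of
cells, put
\[
P_S=\prod_{c\in S}(1-\EE_c)\prod_{c\notin S}\EE_c,\qquad
P=\sum_{|S|\le n}P_S.
\]
The $P_S$ form the Efron--Stein decomposition of the identity \cite{EfS}. We
call $|S|$ the degree. An operator depending only on the parameters in $S_0$
maps the range of $P_S$ into the sum of the ranges of $P_{S'}$ with
$S'\subset S\cup S_0$. By Step 1, the operators $Y=\Pi T\Pi$ and $Y^*$ raise
the degree by at most $Cm$.

Take $p=N^2$. Applying $Y$ and $Y^*$ at most $2p$ times to a vector
$1\otimes\varphi$ never leaves the range of $P$. Summing over an orthonormal
basis of the range of $\Pi$, which has dimension $O(2^{2qN})$, we obtain
\[
\EE\|Y(t)\|^{2p}\le\EE\tr(Y^*Y)^p\le C2^{2qN}\|PYP\|^{2p}.
\]
By Markov's inequality, $\|Y(t)\|\le2\|PYP\|$ with probability at least
$1-2^{-N}$. Since $P$ commutes with $\Pi$, it suffices to prove
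\begin{equation}\label{e:goal}
\|PTP\Pi\|\le Cm^3n\beta+2^{-N+o(N)}.
\end{equation}

\emph{Step 3. The first new step.}
Expand
\[
TP=\sum_g\sum_z\sum_{|S|\le n}T_g(P_S\otimes\chi_z).
\]
For given $(g,z,S)$, call the $i$th step \emph{new} if
\[
\dist\Bigl(y_i,\bigcup_{c\in S}Q_c(1)\Bigr)>iD\delta.
\]
Suppose that the $i$th step is the first new one, and let $c=c(y_i)$. Then
\begin{equation}\label{e:new}
c\notin S,\qquad y_{i'}\notin Q_c(6)\quad\text{for all }i'<i.
\end{equation}
The first assertion is clear. If the second failed, the distance above would be
at most $D\delta+i'D\delta\le iD\delta$.

Group the terms which have a new step according to the length $r$ of $g$, the
index $i$ of the first new step, and the letter $\ell_i$. There are $O(m^2)$
groups. Fix one of them, and cut $g=vu$ at the site of the $i$th step. That is,
take $u=\ell_{i-1}\cdots\ell_1$ if $\ell_i=s$, and $u=\ell_i\cdots\ell_1$ if
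$\ell_i=s^{-1}$. In both cases $y_i=(s,u\cdot z)$.

Since $\ell_i$ is fixed, $v$ and $u$ range independently over two subsets of
$\Gamma_m$. Whether the $i$th step is the first new one depends only on
$(u,z,S)$. The group is therefore equal to
\[
\sum_c\sum_{v,u}T_{vu}E_{c,u},
\]
where $E_{c,u}$ is the sum of $P_S\otimes\chi_z$ over those $(z,S)$ with
$|S|\le n$ for which the $i$th step is the first new one and $c(y_i)=c$.

We have $0\le E_{c,u}\le1$. Fix $(z,S)$, and count the words $u$ which occur. If
$i=1$, there is at most one. If $i>1$, the step $i-1$ is not new. So $z_{i-2}$
or $z_{i-1}$ lies within $(m+1)D\delta$ of the center of one of at most $n$
cells. By Lemma~\ref{l:count}(1), there are at most $Cmn$ possible words $u$.
Each determines $c$. Hence
\begin{equation}\label{e:E}
\sum_{c,u}E_{c,u}^2\le Cmn.
\end{equation}

\emph{Step 4. Localization of the image.}
Call $(c,v)$ \emph{recurrent} if $v'\cdot Q_c(1)$ meets $Q_c(6)$ in $X$ for
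some nonempty suffix $v'$ of $v$. Put $W=v\cdot Q_c(3)$, and define projections
\[
F_{c,v}=\begin{cases}
P\otimes1_W&\text{if $(c,v)$ is recurrent},\\
P(1-\EE_c)\otimes1_W&\text{otherwise}.
\end{cases}
\]
We claim that
\begin{equation}\label{e:insert}
\|(P-F_{c,v})T_{vu}E_{c,u}\Pi\|\le2^{-N+o(N)}.
\end{equation}
The projection $\Pi$ has norm at most $2^{-N}$ from $L^2$ to $H^{-1}$, and there
are $2^{o(N)}$ points $z$. So we may consider a single summand
$P'\otimes\chi_z$ of $E_{c,u}$, where $P'$ is a sum of projections $P_S$. We
need a bound $2^{o(N)}$ from $H^{-1}$ to $L^2$. Note that $u\cdot z\in Q_c(1)$
and, by \eqref{e:new}, $P'=\EE_cP'$.

For every $t$, the range of $U_{vu}\chi_z$ consists of functions supported in
$v\cdot Q_c(2)$. Choose $\theta\in C_c^\infty(W)$ equal to one on this set, with
$\|\theta\|_{C^{r_0}}=2^{o(N)}$. Then
\[
(1-1_W)T_{vu}\chi_z=(1-1_W)[b_{vu},\theta]U_{vu}\chi_z.
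\]
This has the required bound by \eqref{e:b} and (D1), which proves
\eqref{e:insert} in the recurrent case.

If $(c,v)$ is not recurrent, we must also estimate
$\EE_cT_{vu}\chi_z\EE_c$. No site before the $i$th lies in $Q_c(6)$, by
\eqref{e:new}. A later site with label $s$ has the form $(s,v'u\cdot z)$, where
$v'$ is a suffix of $v$. This suffix is nonempty, since otherwise
$\ell_{i+1}\ell_i=ss^{-1}$. So no later site lies in $Q_c(6)$ either. Thus $t_c$
enters only at the $i$th step, and (D2) gives
\[
U_{vu}\chi_z=U'\,U_{\psi_{c,\pm t_c}}\,U''\chi_z.
\]
Here $U'$ and $U''$ are the unitary operators formed from all the other factors,
with $t_c$ replaced by $0$. The operator $U''\chi_z$ has norm $2^{o(N)}$ in
$H^{-1}$, and its range is supported in $Q_c(3/2)$. On such half-densities, the
average of $U_{\psi_{c,\pm t_c}}$ over $t_c$ is, in the chart of $c$, the
convolution with $\varepsilon_j^{-q}\vartheta(\pm\,\cdot/\varepsilon_j)$. Its
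norm from $H^{-1}$ to $L^2$ is $O(\varepsilon_j^{-1})=2^{o(N)}$. Since $b_{vu}$
does not depend on $t_c$, this proves \eqref{e:insert}.

Next, fix $x\in X$ and $S'$ with $|S'|\le n$. We count the pairs $(c,v)$ for
which $F_{c,v}$ is nonzero at $(S',x)$. All of them satisfy
$v^{-1}\cdot x\in Q_c(3)$. By Lemma~\ref{l:count}(1), at most $Cmn$ of them have
$c\in S'$. The others are recurrent. For these, the word $w=v^{-1}$ has a proper
suffix $w'=v'v^{-1}$ with $d(w\cdot x,w'\cdot x)\le C^m\delta$.
Lemma~\ref{l:count}(2) leaves $O(m^2)$ words $v$, and for each of them there are
$O(1)$ cells. Hence
\begin{equation}\label{e:F}
\sum_{c,v}F_{c,v}\le Cmn.
\end{equation}

\emph{Step 5. Summation.}
For unit vectors $\xi$ and $\zeta$, the definition of $\beta$ and the estimates
\eqref{e:E} and \eqref{e:F} give
\begin{align*}
\Bigl|\sum_{c,v,u}\langle T_{vu}E_{c,u}\xi,F_{c,v}\zeta\rangle\Bigr|
&\le\beta\sum_c\Bigl(\sum_u\|E_{c,u}\xi\|^2\Bigr)^{1/2}
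\Bigl(\sum_v\|F_{c,v}\zeta\|^2\Bigr)^{1/2}\\
&\le Cmn\beta.
\end{align*}
There are $O(m^2)$ groups and $2^{o(N)}$ errors of the form \eqref{e:insert}. So
the terms with a new step satisfy \eqref{e:goal}.

The remaining terms have the form $\sum_gT_gE_g$, where $E_g$ is the sum of
$P_S\otimes\chi_z$ over those $(z,S)$ for which no step is new. In particular,
the last step is not new when $g\ne1$. As in Step 3, this gives
$\sum_gE_g^2\le Cmn$. The row $(T_g)_g$ is the row $v=1$ of the matrix defining
$\beta$. Hence these terms have norm at most $\beta(Cmn)^{1/2}$, and
\eqref{e:goal} follows.
\end{proof}

\subsection{The essential norm}
We now remove the factor $N^4$ by applying Proposition~\ref{p:haag} to a high
power of a fixed operator.

\begin{prop}\label{p:ess}
Fix the coefficients $a_g$ in \eqref{e:A}. Then $\|A\|_\ess\le\|A_\lambda\|$
with probability one.
\end{prop}

\begin{proof}
We keep the parameters of Section~\ref{s:haag}. Let $a_g=0$ for $|g|>r_1$, where
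$r_1\ge1$, and put $l=\lfloor m/(2r_1)\rfloor$. Moving all shifts to the right,
we can write
\[
(A^*A)^l=\sum_{g\in\Gamma_m}b_g^\omega U_g^\omega,\qquad
(A_\lambda^*A_\lambda)^l=\sum_{g\in\Gamma_m}b_g^\omega U_g^\omega\otimes\lambda_g.
\]
Each $b_g^\omega$ is a sum of at most $C^m$ products of at most $m$ factors
$U_haU_h^{-1}$, where $|h|\le m$ and $a$ is one of the operators $a_g$, $a_g^*$.

By \eqref{e:pdo} and (D3), changing the parameters of level $j$ changes any
$U_haU_h^{-1}$ with $|h|\le2m$ by $O(8^{-j})$ in norm. Therefore
\begin{equation}\label{e:freeze}
\bigl\|(U_v^\omega)^{-1}b_g^\omega U_v^\omega-
(U_v^{\omega'})^{-1}b_g^{\omega'}U_v^{\omega'}\bigr\|\le\delta^2,
\qquad v,g\in\Gamma_m,
\end{equation}
whenever $\omega$ and $\omega'$ differ only at level $j$.

Let $b_g$ be the value of $b_g^\omega$ when the parameters of level $j$ are set
to zero. The Leibniz rule, \eqref{e:pdo} and (D1) give \eqref{e:b}, since
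$C^{m^2}\le\delta^{-1}$. By \eqref{e:freeze} with $v=1$, the operator
$T=\sum b_gU_g^\omega$ satisfies $\|T-(A^*A)^l\|\le\delta$.

The matrix $(b_{vu}^\omega U_{vu}^\omega)_{v,u\in\Gamma_m}$ is a compression of
$(A_\lambda^*A_\lambda)^l$, because $\lambda_g$ takes the basis vector of
$u^{-1}$ to that of $v$ exactly when $g=vu$. Multiplication by diagonal unitary
matrices turns it into $((U_v^\omega)^{-1}b_{vu}^\omega U_v^\omega)$. So by
\eqref{e:freeze} its norm changes by at most $\delta$ when the parameters of
level $j$ change. Replacing $b_{vu}^\omega$ by $b_{vu}$ costs at most $\delta$
more. Thus, for every $\omega$,
\[
\beta\le\|A_\lambda\|^{2l}+2\delta.
\]

Condition (G) does not depend on the parameters of level $j$. Since
$e^{(2m)^{1/4}}=o(j)$, Proposition~\ref{p:stab}(2) and (D3) show that it holds
almost surely for all large $N$. Apply Proposition~\ref{p:haag} conditionally on
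the other levels, and then the Borel--Cantelli lemma. Almost surely, for all
large $N$,
\[
\|A\Pi_N\|^{2l}\le\|\Pi_N(A^*A)^l\Pi_N\|\le
N^4\bigl(\|A_\lambda\|^{2l}+2\delta\bigr)+2\delta.
\]
The first inequality is Jensen's inequality for the spectral measures of
$A^*A$. Since $N^{1/l}\to1$ and $\delta^{1/l}\to0$, we get
\begin{equation}\label{e:limsup}
\limsup_{N\to\infty}\|A\Pi_N\|\le\|A_\lambda\|.
\end{equation}

Let $p_i$, $i\in\mathbb Z$, be the spectral projection of $\Lambda$ for
$[2^i,2^{i+1})$. As $A$ is bounded in $H^{\pm1}$, we have
$\|p_iAp_{i'}\|\le C2^{-|i-i'|}$. Fix $K\ge1$ and put
$\pi_N=p_N+\dots+p_{N+K-1}$. The operator
\[
\frac1K\sum_{N\in\mathbb Z}\pi_NA\pi_N=
\sum_{i,i'}\Bigl(1-\frac{|i-i'|}K\Bigr)_+p_iAp_{i'}
\]
differs from $A$ by $O(1/K)$ in norm. Sorting $N$ by its residue modulo $K$
exhibits it as an average of $K$ block diagonal operators with blocks of finite
rank. Since $\pi_N\le\Pi_N$ for $N\ge K$, its essential norm is at most
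$\|A_\lambda\|$ by \eqref{e:limsup}. Let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The assertion on fixed points is Proposition~\ref{p:stab}(1). The algebra
$\bar\Psi^0(X)$ is separable, and both sides of the inequality in
Proposition~\ref{p:ess} are norm continuous in the coefficients. So, almost
surely, that inequality holds for all finite sums simultaneously.

By (F1), we obtain a surjective $*$-homomorphism
$\bar\Psi^0(X)\rtimes_r\Gamma\to\fA_f/\cK$. It vanishes on
$\cK\rtimes_r\Gamma$. By (F2), it factors through $C(S^*X)\rtimes_r\Gamma$, and
the resulting map is injective on $C(S^*X)$. The fixed set in $S^*X$ of any
$g\ne1$ lies over a countable subset of $X$, so it has empty interior. By (F3),
the map is an isomorphism, and hence an isometry.
\end{proof}

\section{Spectral gap and geometry of foliated bundles}
In this section we prove Theorems~\ref{t:gap}, \ref{t:orbit} and~\ref{t:fol}.
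By Kesten's theorem \cite{Ke}, the operator
$R_\lambda=\frac1{2k}\sum(\lambda_s+\lambda_s^{-1})$ has spectrum
$[-\varrho,\varrho]$. So Theorem~\ref{t:gap}(1) follows from
Theorem~\ref{t:main}. It remains to exclude nonconstant eigenfunctions with
eigenvalue $\pm1$.

Assume that we are in a conservative case, so that $U_su=u\circ f_s^{-1}$. Fix
$\kappa=\pm1$, put $W_s=\kappa U_s$, and let
\[
\cN=\Ker(1-\kappa R)=\{u:W_su=u\text{ for all }s\in\Sigma\}.
\]
For a cell $c$ with label $s$, define $\cN_c\supset\cN$ by the same equations,
except that $W_s^{-1}u=u$ is required only outside $Q_c(5)$. By (D2), $\cN_c$
does not depend on $t_c$ if the level of $c$ is large.

\begin{lem}\label{l:remove}
Suppose that $\|R\|_\ess<1$ and that $x\in X$ has trivial stabilizer. Then
$\cN_c=\cN$ for every cell $c$ of sufficiently large level with $x\in Q_c(1)$.
\end{lem}

\begin{proof}
Choose $\gamma\in[\varrho,1)$ such that the spectrum of $\kappa R$ on
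$\cN^\perp$ lies in $[-1,\gamma]$. Choose a real polynomial $p$ with
$1\le(1-y)p(y)\le3/2$ on this interval. If the level of $c$ is large, then
$f_g(Q_c(5))$ is disjoint from $Q_c(5)$ for $0<|g|\le\deg p+2$.

Let $u\in\cN_c$ be orthogonal to $\cN$. The function $w=W_s^{-1}u-u$ is
supported in $Q_c(5)$, and
\[
v:=(1-\kappa R)u=\frac1{2k}(W_s-1)w.
\]
Hence
\[
\frac{\|w\|^2}{2k}=\langle u,v\rangle=\langle(1-\kappa R)^{-1}v,v\rangle
\le\langle p(\kappa R)v,v\rangle.
\]
By disjointness, only the identity of $\Gamma$ contributes when the last
expression is expanded in terms of $w$. Let $\tau$ be the canonical trace of
$C_r^*(\Gamma)$. Using the symmetry between the generators, we find
\begin{align*}
\langle p(\kappa R)v,v\rangle
&=\frac{\|w\|^2}{4k^2}\,\tau\bigl(p(R_\lambda)(2-\lambda_s-\lambda_s^{-1})\bigr)\\
&=\frac{\|w\|^2}{2k^2}\,\tau\bigl(p(R_\lambda)(1-R_\lambda)\bigr)
\le\frac{3\|w\|^2}{4k^2}.
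\end{align*}
Since $k\ge2$, this forces $w=0$. Thus $u\in\cN$, and so $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}(2)]
The event $\cN_c=\cN$ is measurable, since both spaces are kernels of strongly
continuous families of operators. By Fubini's theorem, the following holds
almost surely for all cells $c$: if $\cN_c=\cN$, then this equality persists for
a set $J_c$ of values of $t_c$ of positive measure, the other parameters being
fixed. Fix an $\omega$ with this property for which Theorem~\ref{t:gap}(1) and
Proposition~\ref{p:stab}(1) hold.

Let $u\in\cN$, let $x$ have trivial stabilizer, and take $c$ as in
Lemma~\ref{l:remove}. Since $\cN_c$ does not depend on $t_c$, (D2) gives
\[
u\circ f'\circ\psi_{c,t}\circ f''=\kappa u\qquad\text{for all }t\in J_c.
\]
Therefore, in the chart of $c$, the function $u'=u\circ f'$ satisfies
$u'(y+\varepsilon_jt)=u'(y+\varepsilon_jt')$ for almost every $y\in Q_c(2)$,
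whenever $t,t'\in J_c$. By the Steinhaus theorem, $J_c-J_c$ contains a
neighborhood of zero. Hence $u'$ is almost everywhere constant on $Q_c(3/2)$,
and $u$ is almost everywhere constant on $Q_c(1)$.

Thus $u$ is locally constant, up to null sets, on an open set with countable
complement. Since $q\ge2$, this open set is connected, and $u$ is constant. So
neither $1$ nor $-1$ is an eigenvalue of $R$ on the functions of mean zero.
Together with (1), this proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:orbit}]
Use the Riemannian density to identify functions, half-densities and densities.
For real $\nu$,
\[
\Lambda^\nu\cT\Lambda^{-\nu}=\frac1{2k}\sum_{|g|=1}a_gU_g,\qquad
a_g\in\Psi^0(X),\quad|\sigma(a_g)|\le L^{|\nu|+q/2}.
\]
The matrices defining the reduced norm of the symbol are dominated entrywise by
$L^{|\nu|+q/2}R_\lambda$. By Theorem~\ref{t:main} and duality, $\cT$ and
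$\cT^*$ have essential norm less than one in $H^\nu$ for $|\nu|\le r+q$.

So $1-\cT^*$ is Fredholm of index zero in both $H^{-q}$ and $H^{r+q}$. In
passing from the first space to the second, its kernel can only decrease. Its
cokernel, which is the kernel of $1-\cT$ in the dual space, can only increase.
Hence the two kernels coincide. A stationary measure belongs to $H^{-q}$, and
therefore to $H^{r+q}\subset C^r$.

In the conservative cases $\cT=R$. On the functions of mean zero in $H^q$, any
point of its spectrum of modulus at least one would be an eigenvalue, which
Theorem~\ref{t:gap}(2) excludes. So its spectral radius there is less than one.
The inclusions $C^q\subset H^q\subset C^0$ complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fol}]
Let $f$ satisfy Theorem~\ref{t:main}. A relatively compact fundamental domain
$B_0\subset\tilde B$ identifies $L^2(M)$ with $L^2(B_0)\otimes L^2(X)$. Put
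$\cK_0=\cK(L^2(B_0))$. Modulo smoothing operators, an element of
$\Psi^{0,-\infty}(M,\cF)$ is a finite sum of operators given, in local
trivializations of $M\to B$, by smooth compactly supported kernels on the base
with values in $\Psi^0(X)U_g$. All such kernels occur. Hence
\[
\bar\Psi^{0,-\infty}(M,\cF)=\cK_0\otimes\fA_f.
\]

No $f_g$ with $g\ne1$ has a trivial germ at any point. So the holonomy covering
of every leaf is $\tilde B$. The regular representation of $G_{\cF_N}$ at a
conormal vector therefore acts in $L^2(\tilde B)=L^2(B_0)\otimes\ell^2(\Gamma)$,
by the matrices which define $\|\cdot\|_r$. Consequently,
\[
\bar S^0(G_{\cF_N})=\cK_0\otimes\bigl(C(S^*X)\rtimes_r\Gamma\bigr),
\]
and $\bar\sigma$ is the identity of $\cK_0$ tensored with the symbol map of
$\fA_f$. Tensoring the sequence of Theorem~\ref{t:main} with $\cK_0$ gives the
required exact sequence.

Finally, let $\varphi$ be an even function with $\hat\varphi\in C_c^\infty(\RR)$.
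By finite propagation speed, there are finitely many $k_g\in\cK_0$ such that
\[
\varphi(\sqrt{\Delta_F})=\sum_gk_g\otimes U_g,\qquad
\varphi(\sqrt{\Delta_{\tilde B}})=\sum_gk_g\otimes\lambda_g.
\]
The exact sequence shows that the essential norm of the first operator equals
the norm of the second. By density, this holds for all even
$\varphi\in C_0(\RR)$. Hence the essential spectrum of $\Delta_F$ is the
spectrum of $\Delta_{\tilde B}$.
\end{proof}

\end{document}
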